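\documentclass[12pt, reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\title[Decay for the dispersion generalized BO equation]{On the long time decay of finite energy solutions to the dispersion generalized Benjamin-Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ve}{\varepsilon}

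\begin{document}

\begin{abstract}
We consider the equation $\partial_tu+\partial_x(-D^\alpha u+u^2)=0$ in the whole range $1\le\alpha\le2$. We prove that the energy of every finite energy solution converges to zero, as time goes to infinity, in every region $|x|\le o(t)$. The region is optimal, and no smallness, spatial decay or $L^1$ bound is assumed. For $1<\alpha<2$, where no integrable structure is available, only the limit infimum was known to vanish, and only under an a priori bound on the $L^1$-norm. We also obtain a global in time local decay estimate with no weight in time, and we show that the energy splits into a nonpositive part going to the right and a nonnegative part going to the left. The main new ingredient is a trilinear inequality which shows that the energy flux has a definite sign for data of any size, although the equation has solitons.
\end{abstract}

\maketitle

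\section{Introduction and main results}

We study the large time behavior of real solutions to the initial value problem (IVP) for the dispersion generalized Benjamin-Ono equation
\be\label{eq}
\begin{cases}
\partial_tu+\partial_x(-D^\alpha u+u^2)=0,\qquad (t,x)\in\R\times\R,\quad 1\le\alpha\le2,\\
u(x,0)=u_0(x),
\end{cases}
\ee
where $D^s$ is the Fourier multiplier with symbol $|\xi|^s$.

The case $\alpha=1$ is the Benjamin-Ono (BO) equation \cite{Be,On}, and $\alpha=2$ is the Korteweg-de Vries (KdV) equation \cite{KdV}. Both are completely integrable. For $1<\alpha<2$ no Lax pair is known, and the conserved quantities at our disposal are $\int u\,dx$, $\int u^2dx$ and the energy
\be\label{energy}
E(u)=\int e(u)\,dx,\qquad e(u):=\frac12(D^{\alpha/2}u)^2-\frac13u^3.
\ee

The IVP \eqref{eq} is globally well-posed in the energy space; see \cite{IK} for $\alpha=1$, \cite{HIKK,MV} for $1<\alpha<2$ and \cite{KPV} for $\alpha=2$. We shall use this theory in the following form. Each real $u_0\in H^{\alpha/2}(\R)$ generates a solution $u\in C(\R:H^{\alpha/2}(\R))$ which conserves $\int u^2dx$ and $E$, and which is the limit, in $C([-T,T]:H^{\alpha/2}(\R))$ for every $T$, of global solutions in $C(\R:H^\infty(\R))$. We call $u$ a \emph{finite energy solution}. By the Gagliardo-Nirenberg inequality,
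\be\label{bound}
\sup_{t\in\R}\|u(t)\|_{H^{\alpha/2}}\le C.
\ee
Here and below, $C$ denotes a constant which depends only on $\alpha$ and on an upper bound for $\|u_0\|_{H^{\alpha/2}}$.

\medskip

Equation \eqref{eq} has solitary waves
\be\label{soliton}
u(x,t)=c\,Q\big(c^{1/\alpha}(x-ct)\big),\qquad c>0,\qquad D^\alpha Q+Q=Q^2,
\ee
see \cite{FL}, while linear waves have the negative group velocity $-(1+\alpha)|\xi|^\alpha$. The soliton resolution conjecture therefore predicts that nothing survives in the slow region $|x|\ll t$ between the two. The following is known about this region.

\medskip

{\it (i)} Mu\~noz and Ponce \cite{MP} considered $H^1$ solutions of the BO equation such that
\be\label{L1}
\|u(t)\|_{L^1}\le c_0\langle t\rangle^a\qquad\text{for some }a\in[0,1/2),\qquad\langle t\rangle:=(1+t^2)^{1/2},
\ee
and proved that
\be\label{liminf}
\liminf_{t\uparrow\infty}\int_{|x|\le c\,t^{1-a}/\log t}\big(u^2+(D^{1/2}u)^2\big)(x,t)\,dx=0.
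\ee
They left open whether the limit infimum can be replaced by a limit.

\medskip

{\it (ii)} Results of the type \eqref{liminf}, again under \eqref{L1}, were obtained for $1<\alpha<2$ by Linares, Mendez and Ponce \cite{LMP}, and for the intermediate long wave equation in \cite{MPS}. For the BO equation, Freire, Linares, Mu\~noz and Ponce \cite{FLMP} removed \eqref{L1} in a smaller region, still with a limit infimum. For KdV type equations see \cite{MP2}.

\medskip

{\it (iii)} At the endpoints, integrability gives much more. Gassot, G\'erard and Miller \cite{GGM} proved soliton resolution for the BO equation with regular and decaying data; see also \cite{PT}, and \cite{BKV} for $L^2$ data near a multisoliton. These works rest on the Lax operator and do not apply when $1<\alpha<2$.

\medskip

The virial arguments in {\it (i)} and {\it (ii)} show that a wave cannot stay in the slow region. They do not prevent it from coming back along a sparse sequence of times. For that one needs a quantity which crosses the region in one direction only. The mass is not such a quantity, since solitons carry it to the right and radiation carries it to the left. We show that the energy is one.

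Our main result is the following.

\begin{thm}\label{TH1}
Let $1\le\alpha\le2$ and let $u$ be any finite energy solution of \eqref{eq}. Then, for every $\delta\in(0,1]$,
\be\label{main1}
\limsup_{t\uparrow\infty}\ \sup_{|x_0|\le\delta t}\ \int_{|x-x_0|\le1/\delta}u^2(x,t)\,dx\le C\delta^{1/4}
\ee
and
\be\label{main2}
\limsup_{t\uparrow\infty}\int_{|x|\le\delta t}\big((D^{\alpha/2}u)^2+|u|^3\big)(x,t)\,dx\le C\delta^{1/8}.
\ee
Hence, for any positive function $\mu(t)=o(t)$,
\be\label{main3}
\lim_{t\uparrow\infty}\int_{|x|\le\mu(t)}\big((D^{\alpha/2}u)^2+|u|^3\big)(x,t)\,dx=0.
\ee
If $\alpha>1$, one also has $\sup_{|x|\le\mu(t)}|u(x,t)|\to0$. If \eqref{L1} holds with $a=0$, then the term $u^2$ may be added to the integrand in \eqref{main3}.
\end{thm}

The second result gives space-time bounds which are uniform on bounded sets of the energy space. As in \cite{KM,MP}, we fix the weight
\be\label{phi}
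\phi(x)=\frac\pi2+\arctan x,\qquad\phi'(x)=\frac1{1+x^2}.
\ee

\begin{thm}\label{TH2}
Under the hypotheses of Theorem \ref{TH1}, for every $x_0\in\R$ and $b\in(1/3,1)$,
\be\label{st1}
\int_\R\frac1{\langle t\rangle^b}\int\phi'\Big(\frac{x-x_0}{\langle t\rangle^b}\Big)\big((D^\alpha u)^2+u^4\big)(x,t)\,dx\,dt\le C_b,
\ee
and, for every $\ve>0$,
\be\label{st2}
\Big|\Big\{t\in\R\,:\,\int_{|x-x_0|\le1}u^2(x,t)\,dx>\ve\Big\}\Big|\le C\ve^{-6}.
\ee
In particular, for every $q>12$,
\be\label{st3}
\sup_{x_0\in\R}\int_\R\|u(t)\|^q_{L^2(|x-x_0|\le1)}\,dt\le C_q.
\ee
\end{thm}

The third result describes where the energy goes.

\begin{thm}\label{TH3}
Under the hypotheses of Theorem \ref{TH1}, there exist numbers $E_+\le0\le E_-$ with $E_++E_-=E(u_0)$ such that, for any function $\rho(t)=o(t)$,
\be\label{split}
\lim_{t\uparrow\infty}\int_{\pm(x-\rho(t))>0}e(u)(x,t)\,dx=E_\pm.
\ee
If $E_\pm=0$ for one of the two signs, then for that sign
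\be\label{half}
\lim_{t\uparrow\infty}\int_{\pm x>0}\big((D^{\alpha/2}u)^2+|u|^3\big)(x,t)\,dx=0.
\ee
If $E_+<0$, which is always the case when $E(u_0)<0$, then there is $\delta>0$ such that
\be\label{persist}
\liminf_{t\uparrow\infty}\int_{x>\delta t}u^3(x,t)\,dx\ge|E_+|.
\ee
\end{thm}

\begin{rem}
The solitons \eqref{soliton} have arbitrarily small speed and size, so $o(t)$ cannot be replaced in \eqref{main3} by any fixed multiple of $t$. The symmetry $u(x,t)\mapsto u(-x,-t)$ gives the corresponding statements as $t\downarrow-\infty$.
\end{rem}

\begin{rem}
For $a=0$, Theorem \ref{TH1} answers the question of \cite{MP}, in a larger region and for every $\alpha\in[1,2]$. For the term $(D^{\alpha/2}u)^2$ it does so with no hypothesis like \eqref{L1}. This matters because the $L^1$-norm of a free wave typically grows like $t^{1/2}$.
\end{rem}

\begin{rem}
Suppose that $u\not\equiv0$ and that $\{u(\cdot+x(t),t):t\ge0\}$ is precompact in $H^{\alpha/2}(\R)$ for some continuous $x(t)$, as for a moving breather. By \eqref{main1}, $|x(t)|\ge\delta t$ for some $\delta>0$ and all large $t$. By Theorem \ref{TH3}, $E(u_0)\ne0$, and the direction of motion is opposite to the sign of the energy. Thus no coherent structure can wander with zero mean velocity.
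\end{rem}

\begin{rem}
We do not prove the soliton resolution conjecture. We do not classify the waves which survive in $|x|\ge\delta t$; in particular, localized waves of positive energy moving to the left are not excluded. Also, without an $L^1$ bound we prove the decay of $\int u^2dx$ on windows of bounded length, as in \eqref{main1}, and not on the whole slow region. We cannot rule out that some mass spreads there at ever larger scales while its amplitude tends to zero.
\end{rem}

Let us describe the proof. Formally, solutions of \eqref{eq} satisfy
\[
\frac d{dt}\int x\Big(\frac12uD^\alpha u-\frac13u^3\Big)dx=-\frac12\int J(u)\,dx,
\]
where
\be\label{flux}
J(u):=(1+\alpha)(D^\alpha u)^2-(2+\alpha)\,u^2D^\alpha u+u^4.
\ee
For defocusing equations the analogous flux has a sign, and this was exploited by Tao \cite{Ta} and by Kim and Kwon \cite{KK}. Here \eqref{flux} is an indefinite quadratic form in $(D^\alpha u,u^2)$. For $\alpha=1$ its integral is nonnegative because of integrability: it is a multiple of the conserved quantity $\|L_u\Pi u\|_2^2$ of \cite{GGM}. In Lemma \ref{key} we prove that it is coercive for every $\alpha\in[1,2]$. To do so we write $\int u^4dx$ as a sum of squares, and then use the symmetry of the cubic term to distribute it among these squares.

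The coercivity gives an almost monotonicity formula for the energy on the right of a moving point, in the spirit of Kato \cite{Ka}, Martel and Merle \cite{MM} and Kenig and Martel \cite{KM}. As in \cite{MP}, the width of the weight depends on time. However, we adapt the weight to each space-time point under study: it narrows on approaching that point and widens afterwards. Each return of a wave to the slow region then costs a definite amount of energy, and only a finite amount is available.

\medskip

Section 2 contains the trilinear inequality and the commutator estimates. The monotonicity formula is derived in Section 3. Theorem \ref{TH1} is proved in Section 4, and Theorems \ref{TH2} and \ref{TH3} in Section 5.

\section{Preliminary estimates}

We normalize the Fourier transform by $v(x)=\int e^{ix\xi}\,\widehat v(\xi)\,d\xi$. Thus $\widehat{vw}=\widehat v*\widehat w$ and $\|v\|_2^2=2\pi\|\widehat v\|_2^2$.

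\begin{lem}\label{key}
Let $1\le\alpha\le2$. There is a constant $\kappa_\alpha$ with
\be\label{threshold}
\kappa_\alpha^2<\frac{4(1+\alpha)}{(2+\alpha)^2}
\ee
such that, for every real $v\in H^\alpha(\R)$,
\be\label{tri}
\Big|\int v^2D^\alpha v\,dx\Big|\le\kappa_\alpha\|D^\alpha v\|_2\,\|v^2\|_2.
\ee
Consequently, there is $\gamma=\gamma(\alpha)>0$ such that
\be\label{coercive}
\int J(v)\,dx\ge\gamma\int\big((D^\alpha v)^2+v^4\big)dx.
\ee
\end{lem}

The right-hand side of \eqref{threshold} is at most $8/9$, so the Cauchy-Schwarz inequality is not enough. There is little room: for $\alpha=1$ the soliton shows that $\kappa_1^2\ge4/5$.

\begin{proof}
Condition \eqref{threshold} says that the form $(1+\alpha)X^2-(2+\alpha)\kappa_\alpha XY+Y^2$ is positive definite, so \eqref{coercive} follows from \eqref{tri}. To prove \eqref{tri} we may assume by density that $\widehat v\in C_0^\infty(\R)$. For $\xi>0$ define
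\[
g_\xi(r)=\xi\,\widehat v(r\xi)\,\widehat v((1-r)\xi),\quad0<r<1,\qquad\quad h_\xi(\eta)=\widehat v(\xi+\eta)\,\overline{\widehat v(\eta)},\quad\eta>0.
\]
Then $g_\xi(r)=g_\xi(1-r)$, and since $v$ is real,
\be\label{vsq}
\widehat{v^2}(\xi)=\int_0^1g_\xi(r)\,dr+2\int_0^\infty h_\xi(\eta)\,d\eta.
\ee
For $z>0$ and $0<\theta<1/2$ set
\be\label{FG}
\begin{aligned}
F_\xi(z)&=\int_\R e^{-z(|\eta|+|\xi-\eta|)/\xi}\,\widehat v(\eta)\,\widehat v(\xi-\eta)\,d\eta\\
&=e^{-z}\Big(\int_0^1g_\xi(r)\,dr+2\int_0^\infty e^{-2z\eta/\xi}h_\xi(\eta)\,d\eta\Big),\\
G_\xi(\theta)&=\int_\theta^{1-\theta}g_\xi(r)\,dr.
\end{aligned}
\ee

\medskip

\noindent{\it Step 1. A sum of squares.} We claim that
\be\label{sos}
\int v^4dx=12\pi\int_0^\infty\Big(\|F_\xi\|^2_{L^2(0,\infty)}+\|G_\xi\|^2_{L^2(0,1/2)}\Big)d\xi.
\ee
The first term is the one given by the Stroock-Varopoulos inequality \cite{Va} along the Poisson semigroup. The second is its exact defect, which is related to the Schatten $4$-norm of a Hankel operator, cf. \cite{JUW}. We verify \eqref{sos} directly.

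Let $\Gamma=\{\xi_1+\xi_2+\xi_3+\xi_4=0\}$, with the measure $d\xi_1d\xi_2d\xi_3$, and let $V=\prod_{j=1}^4\widehat v(\xi_j)$. Then $\int v^4dx=2\pi\int_\Gamma V$. Integrating in $z$ and symmetrizing, we get
\be\label{sos1}
\int_0^\infty\|F_\xi\|_2^2\,d\xi=\int_{\Gamma\cap\{\xi_1+\xi_2>0\}}\frac{\xi_1+\xi_2}{\sum_j|\xi_j|}\,V=\frac16\int_\Gamma N\,V,
\ee
where
\[
N=\frac{|\xi_1+\xi_2|+|\xi_1+\xi_3|+|\xi_1+\xi_4|}{|\xi_1|+|\xi_2|+|\xi_3|+|\xi_4|}
\]
is a symmetric function on $\Gamma$. If three of the $\xi_j$ have the same sign, then $N=1$. Otherwise, up to one of six arrangements of the signs,
\[
(\xi_1,\xi_2,\xi_3,\xi_4)=\big(r\xi,\ (1-r)\xi,\ -r'\xi,\ -(1-r')\xi\big),\qquad\xi>0,\quad r,r'\in(0,1),
\]
the measure is $\xi^2d\xi\,dr\,dr'$, and
\[
1-N=\frac{1-|r-r'|-|1-r-r'|}2=\min\{r,1-r,r',1-r'\}.
\]
This minimum is the length of the set of $\theta\in(0,1/2)$ for which both $r$ and $r'$ lie in $(\theta,1-\theta)$. Therefore
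\[
\frac16\int_\Gamma(1-N)\,V=\int_0^\infty\|G_\xi\|_2^2\,d\xi.
\]
Adding this to \eqref{sos1} proves \eqref{sos}.

\medskip

\noindent{\it Step 2. The cubic term.} Write $s=1-r$. For a bounded real function $\sigma$ on $(0,1)$ put
\[
T(\sigma)=4\pi\re\int_0^\infty\xi^\alpha\,\overline{\widehat v(\xi)}\int_0^1\sigma(r)g_\xi(r)\,dr\,d\xi.
\]
If $q$ is bounded and real, then
\be\label{swap}
4\pi\re\int_0^\infty\xi^\alpha\,\overline{\widehat v(\xi)}\;2\int_0^\infty q\Big(\frac\xi{\xi+\eta}\Big)h_\xi(\eta)\,d\eta\,d\xi=T\big(r^\alpha q(r)+s^\alpha q(s)\big).
\ee
Indeed, conjugate the integrand, substitute $(\xi,\eta)=(r\xi',s\xi')$, and use the symmetry of $g_{\xi'}$. By Plancherel's identity, \eqref{vsq} and \eqref{swap} with $q=1$,
\be\label{cubic1}
\int v^2D^\alpha v\,dx=T(1+r^\alpha+s^\alpha).
\ee

Let $\beta\in\R$ be a parameter and let
\[
p(z)=e^{-z}\big(2+\beta(2-4z)\big),\qquad\text{so that}\qquad\|p\|^2_{L^2(0,\infty)}=2+2\beta^2.
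\]
From \eqref{FG} one finds
\[
\int_0^\infty p\,F_\xi\,dz=\int_0^1g_\xi\,dr+2\int_0^\infty q\Big(\frac\xi{\xi+\eta}\Big)h_\xi(\eta)\,d\eta,\qquad q(r)=r+\beta r(1-r).
\]
With this choice of $q$, define
\[
\sigma(r)=r^\alpha(1-q(r))+s^\alpha(1-q(s))=r^\alpha s\,(1-\beta r)+s^\alpha r\,(1-\beta s).
\]
Since $\sigma(0)=0$ and $\sigma(r)=\sigma(1-r)$, we have $\int_0^1\sigma g_\xi\,dr=\int_0^{1/2}\sigma'G_\xi\,d\theta$. Hence \eqref{swap} and \eqref{cubic1} give
\[
\int v^2D^\alpha v\,dx=4\pi\re\int_0^\infty\xi^\alpha\,\overline{\widehat v(\xi)}\Big(\int_0^\infty p\,F_\xi\,dz+\int_0^{1/2}\sigma'G_\xi\,d\theta\Big)d\xi.
\]
Now $\|D^\alpha v\|_2^2=4\pi\int_0^\infty\xi^{2\alpha}|\widehat v|^2d\xi$. By the Cauchy-Schwarz inequality and \eqref{sos}, the estimate \eqref{tri} holds as soon as
\be\label{kappa}
3\kappa_\alpha^2\ge2+2\beta^2+\int_0^{1/2}\sigma'(r)^2dr.
\ee

\medskip

\noindent{\it Step 3. The constant.} If $\alpha=1$, then $\sigma=(2-\beta)rs$ and the integral in \eqref{kappa} equals $(2-\beta)^2/6$. Choosing $\beta=2/13$ we may take $\kappa_1^2=34/39<8/9$.

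If $1<\alpha\le2$, we choose $\beta=0$. Then $\sigma(r)=\varphi(r)+\varphi(s)$ with $\varphi(r)=r^\alpha(1-r)$, and
\[
\varphi'(r)\varphi'(s)=(rs)^{\alpha-1}\big((\alpha+1)^2rs-\alpha\big).
\]
Let $B=\int_0^1(rs)^{\alpha-1}dr$, so that $\int_0^1(rs)^\alpha dr=\alpha B/(4\alpha+2)$. We obtain
\[
\int_0^{1/2}\sigma'^2dr=\int_0^1\varphi'^2dr-\int_0^1\varphi'(r)\varphi'(s)\,dr=\frac\alpha{4\alpha^2-1}+\frac{\alpha(1+2\alpha-\alpha^2)}{2(2\alpha+1)}\,B.
\]
Since $r^{\alpha-1}$ increases and $s^{\alpha-1}$ decreases, Chebyshev's inequality gives $B\le\alpha^{-2}$. Also $1+2\alpha-\alpha^2\le2$. So we may take
\[
\kappa_\alpha^2=\frac23+\frac13\Big(\frac\alpha{4\alpha^2-1}+\frac1{\alpha(2\alpha+1)}\Big).
\]
Finally,
\[
\frac{4(1+\alpha)}{(2+\alpha)^2}-\kappa_\alpha^2=\frac{(\alpha-1)\big(\alpha^2(19+7\alpha-8\alpha^2)+4(\alpha-1)\big)}{3\alpha(4\alpha^2-1)(2+\alpha)^2}>0,
\]
because $19+7\alpha-8\alpha^2\ge1$ on $[1,2]$.
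\end{proof}

For a center $\rho\in\R$ and a width $\lambda\ge1$ we shall write
\[
y=\frac{x-\rho}\lambda.
\]
The next estimates are of a standard type, cf. \cite{KM,MP}. We include the proof because we need the weight in \eqref{comm3}.

\begin{lem}\label{commutators}
Let $\chi$ be $\phi$, $\phi'$ or a function in $C_0^\infty(\R)$, and define
\[
\cR_\chi=\big[\partial_xD^\alpha;\chi(y)\big]-\frac{1+\alpha}\lambda\,\chi'(y)D^\alpha.
\]
Then, with constants depending only on $\alpha$ and $\chi$,
\begin{align}
\big\|[D^{\alpha/2};\chi(y)]v\big\|_2&\lesssim\lambda^{-1/2}\|v\|_2,\label{comm0}\\
\big\|[D^\alpha;\chi(y)]v\big\|_2&\lesssim\lambda^{-1}\|v\|_{H^{\alpha/2}},\label{comm1}\\
\|\cR_\chi v\|_2&\lesssim\lambda^{-2}\|v\|_{H^{\alpha/2}},\label{comm2}\\
\|y\,\cR_\phi v\|_2&\lesssim\lambda^{-2}\|v\|_{H^{\alpha/2}}.\label{comm3}
\end{align}
\end{lem}

\begin{proof}
By translation we may take $\rho=0$. Put $\zeta=\xi-\eta$. The commutator of a multiplier with symbol $m$ and the function $\chi(y)$ has, in Fourier variables, the kernel
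\[
\frac{m(\xi)-m(\eta)}{i\zeta}\;\widehat{\chi'}(\lambda\zeta),
\]
and $\widehat{\chi'}$ is bounded and rapidly decreasing. The quotient is bounded by $|\zeta|^{\alpha/2-1}$ if $m=|\xi|^{\alpha/2}$, and by $2(|\eta|+|\zeta|)^{\alpha-1}$ if $m=|\xi|^\alpha$. Since $0\le\alpha-1\le\alpha/2\le1$, Young's inequality gives \eqref{comm0} and \eqref{comm1}.

The kernel of $\cR_\chi$ is $k(\xi,\eta)\widehat{\chi'}(\lambda\zeta)$, where
\[
k(\xi,\eta)=(1+\alpha)\int_0^1\big(|\eta+\theta\zeta|^\alpha-|\eta|^\alpha\big)d\theta.
\]
One has
\[
|k|\lesssim|\zeta|\,(|\eta|+|\zeta|)^{\alpha-1},\qquad|\partial_\xi k|\lesssim(|\eta|+|\zeta|)^{\alpha-1}.
\]
The first bound gives \eqref{comm2}. Multiplication by $y$ corresponds to $i\lambda^{-1}\partial_\xi$, and $\widehat{\phi'}(\zeta)=\frac12e^{-|\zeta|}$. So the kernel of $y\,\cR_\phi$ is bounded by a multiple of
\[
(\lambda^{-1}+|\zeta|)\,e^{-\lambda|\zeta|}\,(|\eta|+|\zeta|)^{\alpha-1},
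\]
which gives \eqref{comm3}.
\end{proof}

We can now localize Lemma \ref{key}.

\begin{lem}\label{local}
For every real $v\in H^\alpha(\R)$, $\rho\in\R$ and $\lambda\ge1$,
\be\label{loc}
\int\phi'(y)J(v)\,dx\ge\frac\gamma4\int\phi'(y)\big((D^\alpha v)^2+v^4\big)dx-\frac{c_\alpha}{\lambda^2}\|v\|^2_{H^{\alpha/2}}.
\ee
\end{lem}

\begin{proof}
Given a small $\ve>0$, choose a nonzero $\chi\in C_0^\infty(-\ve,\ve)$ with $0\le\chi\le1$ and $\int\chi^4\ge(1-\ve)\int\chi^2$. For $z\in\R$ let $\chi_z=\chi(y-z)$, and apply \eqref{coercive} to $\chi_zv$. By \eqref{comm1}, uniformly in $z$,
\[
\|D^\alpha(\chi_zv)-\chi_zD^\alpha v\|_2\le c_\ve\lambda^{-1}\|v\|_{H^{\alpha/2}}.
\]
After absorbing the cross terms we get
\begin{multline*}
\int\Big((1+\alpha)\chi_z^2(D^\alpha v)^2-(2+\alpha)\chi_z^3v^2D^\alpha v+\chi_z^4v^4\Big)dx\\
\ge\frac\gamma2\int\Big(\chi_z^2(D^\alpha v)^2+\chi_z^4v^4\Big)dx-\frac{c_\ve}{\lambda^2}\|v\|^2_{H^{\alpha/2}}.
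\end{multline*}
Multiply by the integrable function $\phi'(z)/\int\chi^2$ and integrate in $z$. Since $|\phi''|\le\phi'$,
\[
\frac1{\int\chi^2}\int\phi'(z)\,\chi^j(y-z)\,dz=(1+O(\ve))\,\phi'(y),\qquad j=2,3,4,
\]
with an absolute constant in $O(\ve)$. We obtain \eqref{loc} with $\gamma/2-O(\ve)$ in place of $\gamma/4$, and it remains to fix $\ve$ small in terms of $\gamma$.
\end{proof}

\section{Monotonicity of the localized energy}

For a finite energy solution $u$ we define
\begin{align*}
\cE(t;\rho,\lambda)&=\int\Big(\frac12D^{\alpha/2}\big(\phi(y)u\big)\,D^{\alpha/2}u-\frac13\phi(y)u^3\Big)dx,\\
\cD(t;\rho,\lambda)&=\int\phi'(y)\big((D^\alpha u)^2+u^4\big)dx\in[0,\infty].
\end{align*}
By \eqref{bound} and \eqref{comm0},
\be\label{Ecomp}
|\cE(t;\rho,\lambda)|\le C,\qquad\Big|\cE(t;\rho,\lambda)-\int\phi(y)\,e(u)\,dx\Big|\le C\lambda^{-1/2}.
\ee
As functions of $u(t)\in H^{\alpha/2}(\R)$, the quantity $\cE$ is continuous and $\cD$ is lower semicontinuous.

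A \emph{path} is a pair $(\rho(t),\lambda(t))$ of Lipschitz functions on an interval $[t_1,t_2]$, with $\lambda\ge1$. Its \emph{action} is
\[
\cA=\int_{t_1}^{t_2}\Big(\frac1{\lambda^3}+\frac{(\rho')^2+(\lambda')^2}\lambda\Big)dt.
\]
Along a path we write $\cE(t)$ and $\cD(t)$ for $\cE(t;\rho(t),\lambda(t))$ and $\cD(t;\rho(t),\lambda(t))$.

\begin{prop}\label{mono}
For every finite energy solution and every path,
\be\label{monotone}
\cE(t_2)+\frac\gamma{16}\int_{t_1}^{t_2}\frac{\cD(t)}{\lambda(t)}\,dt\le\cE(t_1)+C\cA.
\ee
\end{prop}

\begin{proof}
By approximation and Fatou's lemma we may assume that $u\in C(\R:H^\infty(\R))$. Put $w=D^\alpha u-u^2$, so that $\partial_tu=\partial_xw$. For almost every $t$,
\be\label{dE}
\begin{aligned}
\frac{d}{dt}\cE(t)={}&\int\partial_xw\,\Big(\phi(y)w+\frac12[D^\alpha;\phi(y)]u\Big)dx\\
&-\frac1\lambda\int(\rho'+y\lambda')\,\phi'(y)\,u\,\Big(\frac12D^\alpha u-\frac13u^2\Big)dx=:A_1(t)+A_2(t).
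\end{aligned}
\ee
From the definition of $\cR_\phi$,
\[
\partial_x[D^\alpha;\phi(y)]=\frac\alpha\lambda\,\phi'(y)D^\alpha+\cR_\phi.
\]
Since $w\,(w+\alpha D^\alpha u)=J(u)$, an integration by parts gives
\[
A_1(t)=-\frac1{2\lambda}\int\phi'(y)J(u)\,dx-\frac12\int w\,\cR_\phi u\,dx.
\]
By \eqref{comm2}, \eqref{comm3} and \eqref{bound},
\[
\Big|\int w\,\cR_\phi u\,dx\Big|\le\big\|\phi'(y)^{1/2}w\big\|_2\,\big\|(1+y^2)^{1/2}\cR_\phi u\big\|_2\le\frac C{\lambda^2}\,\cD^{1/2}.
\]
Together with Lemma \ref{local} this yields
\[
A_1(t)\le-\frac\gamma{8\lambda}\,\cD+\frac C{\lambda^2}\,\cD^{1/2}+\frac C{\lambda^3}.
\]
Next, $(1+|y|)\phi'(y)^{1/2}\le\sqrt2$ and $\|u\|_2$ is conserved, so
\[
|A_2(t)|\le\frac C\lambda\,\big(|\rho'|+|\lambda'|\big)\,\cD^{1/2}.
\]
We insert these bounds in \eqref{dE}, absorb the terms containing $\cD^{1/2}$, and integrate in time.
\end{proof}

The next lemma shows that the presence of mass in a window at a single time forces a lower bound on the time integral of $\cD$.

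\begin{lem}\label{mass}
Let $u\in C(\R:H^\infty(\R))$ be a solution of \eqref{eq}, and let $x_0,t_0\in\R$ and $L\ge1$. Then
\be\label{massbound}
\Big(\int_{|x-x_0|\le L}u^2(x,t_0)\,dx\Big)^2\le CL^{1/2}\int_{t_0}^{t_0+L^{3/2}}\frac{\cD(t;x_0,L)}L\,dt+\frac CL.
\ee
\end{lem}

\begin{proof}
Let $y=(x-x_0)/L$ and $\cM(t)=\int\phi'(y)u^2dx$. The Cauchy-Schwarz inequality gives $\cM\le(\pi L\,\cD)^{1/2}$. Since $\partial_xD^\alpha$ is skew-symmetric,
\[
\cM'(t)=-\frac1L\int\phi''(y)\Big((1+\alpha)\,uD^\alpha u-\frac43u^3\Big)dx-\int u\,\cR_{\phi'}u\,dx.
\]
Hence $|\cM'|\le CL^{-1}\cD^{1/2}+CL^{-2}$, by \eqref{comm2}. On the interval $I=[t_0,t_0+L^{3/2}]$ we therefore have
\[
\cM(t_0)\le\frac1{|I|}\int_I\cM\,dt+\int_I|\cM'|\,dt\le\frac CL\int_I\cD^{1/2}dt+\frac C{L^{1/2}}.
\]
Squaring, and using the Cauchy-Schwarz inequality in time, we get \eqref{massbound}.
\end{proof}

To study the point $(x_0,t_0)$ at the scale $L\ge1$ we use the path
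\be\label{neck}
\rho(t)=x_0,\qquad\lambda(t)=\max\big\{L,\,|t-t_0|^{1/2}\big\}.
\ee
Its action on any interval is at most
\be\label{neckaction}
\frac{2L^2}{L^3}+2\int_{L^2}^\infty\frac54\,s^{-3/2}ds=\frac7L.
\ee

\begin{cor}\label{event}
Let $u$ be a finite energy solution, and let $t_1\le t_0$ and $t_2\ge t_0+L^2$. Along the path \eqref{neck},
\be\label{eventbound}
\Big(\int_{|x-x_0|\le L}u^2(x,t_0)\,dx\Big)^2\le CL^{1/2}\Big(|\cE(t_1)-\cE(t_2)|+\frac1L\Big).
\ee
\end{cor}

\begin{proof}
For smooth solutions combine \eqref{monotone}, \eqref{massbound} and \eqref{neckaction}, observing that $\lambda(t)=L$ on $[t_0,t_0+L^{3/2}]$. Both sides of \eqref{eventbound} are continuous under the approximation by smooth solutions.
\end{proof}

\section{Proof of Theorem \ref{TH1}}

We first show that the localized energy has essentially the same limit for all weights located in the slow region. For $\delta>0$ let
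\[
S(t,\delta)=\Big\{(\rho,\lambda)\,:\,|\rho|\le\delta t,\ \ \tfrac12t^{1/2}\le\lambda\le\delta t\Big\}.
\]

\begin{lem}\label{limit}
There is a number $E_+$ such that, for every $\delta>0$,
\be\label{Eplus}
\limsup_{t\uparrow\infty}\ \sup_{(\rho,\lambda)\in S(t,\delta)}\big|\cE(t;\rho,\lambda)-\pi E_+\big|\le C\delta.
\ee
\end{lem}

\begin{proof}
The path $(0,t^{1/2})$ has finite action on $[1,\infty)$. By \eqref{monotone} and \eqref{Ecomp}, the function $\cE_*(t):=\cE(t;0,t^{1/2})$ is the sum of a bounded nonincreasing function and a convergent one. We call its limit $\pi E_+$.

Let $t$ be so large that $4\le(2t)^{1/2}\le\delta t$, and let $(\rho,\lambda)\in S(t,\delta)$. We join $(0,(t/2)^{1/2})$ at time $t/2$ to $(\rho,\lambda)$ at time $t$ in three steps of equal duration. In the first step the center stays at $0$, and the square root of the width increases linearly until the width equals $\delta t$. In the second the width stays fixed, and the center moves linearly to $\rho$. In the third the center stays fixed, and the square root of the width decreases linearly until the width equals $\lambda$.

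Recall that $(\lambda')^2/\lambda=4\big((\lambda^{1/2})'\big)^2$. Hence in each step the integrand of the action is at most a constant times $t^{-3/2}+\delta/t$, and so $\cA\le C(t^{-1/2}+\delta)$. In the same way we join $(\rho,\lambda)$ at time $t$ to $(0,(2t)^{1/2})$ at time $2t$. Applying \eqref{monotone} to both paths, we find
\[
\cE_*(2t)-C(t^{-1/2}+\delta)\le\cE(t;\rho,\lambda)\le\cE_*(t/2)+C(t^{-1/2}+\delta),
\]
and \eqref{Eplus} follows.
\end{proof}

\noindent{\it Proof of \eqref{main1}.} Let $|x_0|\le\delta t_0$ and $L=1/\delta$. We apply Corollary \ref{event} with $t_1=t_0/2$ and $t_2=2t_0$. For large $t_0$, the path \eqref{neck} belongs to $S(t_j,2\delta)$ at the times $t_j$, $j=1,2$. By Lemma \ref{limit},
\[
|\cE(t_1)-\cE(t_2)|\le C\delta+o(1)\qquad\text{as }t_0\uparrow\infty,
\]
uniformly in $x_0$. The right-hand side of \eqref{eventbound} is then at most $C\delta^{1/2}+o(1)$, which proves \eqref{main1}.

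\medskip

\noindent{\it Proof of \eqref{main2}.} Let $I_j=[j,j+1]$, $j\in\Z$. By H\"older's inequality and the Sobolev embedding on each $I_j$,
\[
\int_{I_j}|u|^3dx\le\|u\|_{L^2(I_j)}\|u\|^2_{L^4(I_j)},\qquad\sum_j\|u\|^2_{L^4(I_j)}\lesssim\|u\|^2_{H^{1/2}}\le C.
\]
Hence, for any interval or half-line $\Omega$,
\be\label{cubicloc}
\int_\Omega|u|^3dx\le C\sup_{x_0\in\Omega}\Big(\int_{|x-x_0|\le1}u^2dx\Big)^{1/2}.
\ee
With \eqref{main1} this gives
\be\label{cubicdecay}
\limsup_{t\uparrow\infty}\int_{|x|\le\delta t}|u|^3dx\le C\delta^{1/8}.
\ee
By \eqref{bound}, the estimate \eqref{cubicdecay} is also true for $\delta>1$.

Now consider the weight
\[
W(x,t)=\phi\Big(\frac{x+\delta t}{\delta t}\Big)-\phi\Big(\frac{x-\delta t}{\delta t}\Big),
\]
which is bounded above and below by positive absolute multiples of $\phi'(x/(\delta t))$. Splitting into dyadic regions and using \eqref{cubicdecay} and dominated convergence, we obtain
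\[
\limsup_{t\uparrow\infty}\int W|u|^3dx\le C\sum_{n\ge0}4^{-n}(2^n\delta)^{1/8}\le C\delta^{1/8}.
\]
On the other hand, both $(\delta t,\delta t)$ and $(-\delta t,\delta t)$ belong to $S(t,\delta)$ for large $t$. By \eqref{Ecomp} and Lemma \ref{limit},
\[
\limsup_{t\uparrow\infty}\Big|\int W\,e(u)\,dx\Big|\le C\delta.
\]
The last two estimates and \eqref{energy} give
\[
\limsup_{t\uparrow\infty}\int W\,(D^{\alpha/2}u)^2dx\le C\delta^{1/8},
\]
and \eqref{main2} follows.

\medskip

Letting $\delta\downarrow0$ we get \eqref{main3}. If $\alpha>1$, the uniform convergence follows from \eqref{main1} and
\[
\|u\|_{L^\infty(I_j)}\lesssim\|u\|_{L^2(I_j)}^{1-1/\alpha}\,\|u\|_{H^{\alpha/2}}^{1/\alpha}.
\]
The last assertion of the theorem follows from \eqref{main3} and
\[
\int_{|x|\le\mu(t)}u^2dx\le\|u\|_{L^1}^{1/2}\Big(\int_{|x|\le\mu(t)}|u|^3dx\Big)^{1/2}.
\]
This completes the proof of Theorem \ref{TH1}.\qed

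\section{Proof of Theorems \ref{TH2} and \ref{TH3}}

\begin{proof}[Proof of Theorem \ref{TH2}]
The path $(x_0,\langle t\rangle^b)$ has finite action on $\R$ when $1/3<b<1$. So \eqref{st1} follows from \eqref{monotone} and \eqref{Ecomp}.

To prove \eqref{st2} we may assume that $\ve\le\|u_0\|_2^2$ and, by Fatou's lemma, that $u$ is smooth. Fix $T>0$ and let
\[
\Lambda=\Big\{t\in[-T,T]\,:\,\int_{|x-x_0|\le1}u^2(x,t)\,dx>\ve\Big\},
\]
which we suppose nonempty. Let $L\ge1$ be a number to be chosen, and let $\tau_1,\dots,\tau_n$ be a maximal family of points of $\Lambda$ at mutual distances larger than $L^2$. On $[-T,T+L^2]$ consider the path
\[
\rho(t)=x_0,\qquad\lambda(t)=\max\Big\{L,\ \min_j|t-\tau_j|^{1/2}\Big\}.
\]
By maximality, $\lambda=L$ on $\Lambda$. By \eqref{neckaction}, the action is at most $7n/L$. Thus \eqref{monotone} and \eqref{Ecomp} give
\be\label{Theta}
\Theta:=\int_{-T}^{T+L^2}\frac{\cD(t)}{\lambda(t)}\,dt\le C+\frac{Cn}L.
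\ee
The intervals $[\tau_j,\tau_j+L^{3/2}]$ are disjoint, and $\lambda=L$ on each of them. Adding the estimates \eqref{massbound} at the times $\tau_j$ and using \eqref{Theta}, we get
\[
n\ve^2\le CL^{1/2}\Theta+\frac{Cn}L\le C_1L^{1/2}+C_1nL^{-1/2}.
\]
We may assume that $C_1\ge\|u_0\|_2^4$, and we choose $L=(2C_1)^2\ve^{-4}\ge1$. The last term is then equal to $n\ve^2/2$. It follows that $n\le L$, and so $\Theta\le C$ by \eqref{Theta}.

Finally, for $t\in\Lambda$ one has
\[
\ve^2\le2\int_{|x-x_0|\le1}u^4dx\le4\,\cD(t).
\]
Hence $\ve^2|\Lambda|\le4L\Theta\le C\ve^{-4}$. Letting $T\uparrow\infty$ we obtain \eqref{st2}. The bound \eqref{st3} follows by integrating the distribution function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH3}]
Let $E_+$ be given by Lemma \ref{limit}, and set $E_-=E(u_0)-E_+$. Let $\rho(t)=o(t)$ and $\delta\in(0,1)$. For large $t$, the function
\[
\frac1\pi\,\phi\Big(\frac x{\delta t}\Big)-\mathbf 1_{\{x>\rho(t)\}}
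\]
is bounded in absolute value by $1$ everywhere, and by $\delta^{1/2}$ when $|x|\ge\delta^{1/2}t$. Therefore \eqref{Ecomp}, \eqref{Eplus} and \eqref{main2}, the latter with $\delta^{1/2}$ in place of $\delta$, give
\[
\limsup_{t\uparrow\infty}\Big|\int_{x>\rho(t)}e(u)\,dx-E_+\Big|\le C\delta^{1/16}.
\]
Letting $\delta\downarrow0$ and using the conservation of energy, we get \eqref{split}.

Next we observe that, for fixed $x_0$, $t_0$ and $L$, the path \eqref{neck} eventually lies in $S(t,\delta)$ for every $\delta>0$. By Lemma \ref{limit}, along this path
\be\label{end}
\lim_{t\uparrow\infty}\cE(t)=\pi E_+.
\ee
Taking $t_0=0$ and using \eqref{monotone}, \eqref{neckaction} and \eqref{Ecomp}, we find
\[
\pi E_+\le\int\phi\Big(\frac{x-x_0}L\Big)e(u_0)\,dx+CL^{-1/2}.
\]
We let $x_0\to\pm\infty$ and then $L\uparrow\infty$. This gives $E_+\le0$ and $E_+\le E(u_0)$, that is, $E_-\ge0$.

To prove \eqref{half}, fix $\delta\in(0,1]$ and $L\ge1$, and let $\pm x_0\ge\delta t_0$ with $t_0\ge L^2$. At time $0$ the path \eqref{neck} has center $x_0$ and width $t_0^{1/2}$. As $t_0\uparrow\infty$, by \eqref{Ecomp} and dominated convergence, $\cE(0)$ tends to $0$ for the upper sign and to $\pi E(u_0)$ for the lower sign, uniformly in $x_0$. We apply Corollary \ref{event} with $t_1=0$ and let $t_2\uparrow\infty$. By \eqref{end},
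\[
\limsup_{t_0\uparrow\infty}\ \sup_{\pm x_0\ge\delta t_0}\Big(\int_{|x-x_0|\le1}u^2(x,t_0)\,dx\Big)^2\le CL^{1/2}\Big(|E_\pm|+\frac1L\Big).
\]
Suppose that $E_\pm=0$. Letting $L\uparrow\infty$, using \eqref{main1} in the remaining region, and then letting $\delta\downarrow0$, we obtain
\[
\lim_{t\uparrow\infty}\ \sup_{\pm x_0\ge0}\int_{|x-x_0|\le1}u^2(x,t)\,dx=0.
\]
By \eqref{cubicloc}, $\int_{\pm x>0}|u|^3dx\to0$. Since $\int_{\pm x>0}e(u)\,dx\to0$ by \eqref{split}, we conclude that \eqref{half} holds.

Finally, suppose that $E_+<0$. Since $u^3\ge-3e(u)$, the limit \eqref{split} and the estimate \eqref{cubicdecay} give
\[
\liminf_{t\uparrow\infty}\int_{x>\delta t}u^3dx\ge3|E_+|-C\delta^{1/8}.
\]
This proves \eqref{persist} for small $\delta$.
\end{proof}

\end{document}
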